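\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{algorithm, algorithmic}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{\Large Optimal Online Subadditive Network Design via Growth Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the randomized competitive ratio of online subadditive network design. Terminal pairs arrive in an unknown metric, and each pair must be routed immediately. An edge costs its length times $f(I)$, where $I$ is the set of requests using it and $f$ is an arbitrary monotone subadditive set function. The problem contains Steiner forest, rent-or-buy, multicommodity buy-at-bulk and robust network design. For $k$ terminals, a ratio of $O(\log k)$ was known for particular functions $f$, while the best general bound was $O(\log^2 k)$.

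We obtain the following results.
\begin{enumerate}
\item A randomized $O(\log k)$-competitive algorithm for every $f$. This matches the $\Omega(\log k)$ lower bound for online Steiner tree.
\item A polynomial-time version with ratio $O(\log k\log\log k)$.
\item A lower bound of $\Omega(\log^2 k/\log\log k)$ for algorithms that do not look at $f$. In particular, routing on a tree built from the metric alone cannot give the optimal ratio.
\end{enumerate}
Our algorithm chooses the size of its clusters according to how fast the cost of the offline optimum grows around a terminal. These growth rates telescope across distance scales, and clusters chosen from outdated information have exponentially small cost.
\end{abstract}

\section{Introduction}

We study online network design with general economies of scale. Requests $(s_i,t_i)$ arrive one at a time, and the algorithm must commit to an $s_i$--$t_i$ path $P_i$ before it sees the next request. The cost of its solution is
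\begin{equation}\label{eq:cost}
\sum_e d(e)\, f(\{i : e\in P_i\}),
\end{equation}
where $d$ is a metric and $f$ is a function on sets of requests. We assume only that $f(\emptyset)=0$, that $f$ is monotone, and that $f(I\cup I')\le f(I)+f(I')$. This is the \emph{online subadditive network design} problem~\cite{AA,BFU}. Throughout, $k$ is the number of distinct terminals and $n$ is the size of the underlying metric, which may be much larger.

Two lines of work address this problem. The first treats one function $f$ at a time. It has produced $O(\log k)$-competitive algorithms for Steiner tree~\cite{IW}, Steiner forest~\cite{BC}, rent-or-buy~\cite{AAB,Umboh}, Steiner network with edge duplication~\cite{Umboh} and single-sink buy-at-bulk~\cite{GRTU}. Umboh~\cite{Umboh} gave several of these results a common explanation: the algorithm pays at most a constant times the optimum on any hierarchically separated tree that dominates the terminal metric. The algorithms themselves rely on the particular form of $f$.

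The second line handles all $f$ at once by routing on a random tree. This gives $O(\log n)$ when the metric is known in advance~\cite{AA,FRT}. When the tree must be built online, the best known ratio is $O(\log^2k)$~\cite{BFU,CH}. Roughly, one logarithm is lost at every distance scale and another in the number of scales.

Our main contribution is to close the gap between the two lines: the ratio $O(\log k)$ is achievable for every $f$. Like the algorithms of the first line, ours consults the costs incurred near a terminal. Like those of the second, it routes through random clusters and uses nothing about $f$ beyond monotonicity and subadditivity.

\subsection{Our Results}

The algorithm knows neither the metric nor $k$. When a terminal arrives, its distances to earlier terminals are revealed. The algorithm routes through terminals that have arrived, and may query $f$ on any set of requests that have arrived. The optimum may use all points of the metric. The input is fixed before the algorithm makes its random choices.

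\paragraph{Subadditive network design.}
Bartal, Fandina and Umboh~\cite{BFU} gave a randomized algorithm with ratio $O(\min\{\log k\log(k\lambda),\log^3k\})$, where $\lambda$ measures the range of $f$. Coester and Huang~\cite{CH} obtained $O(\log^2k)$ from online monotone embeddings. Our first result removes the remaining logarithm.

\begin{theorem}\label{thm:main}
There is a randomized $O(\log k)$-competitive algorithm for online subadditive network design.
\end{theorem}

This is optimal, because the $\Omega(\log k)$ lower bound for online Steiner tree~\cite{IW} also holds for randomized algorithms. The theorem covers the following costs, among others, with arbitrary sources and sinks.
\begin{itemize}
\item Buy-at-bulk, where $f(I)$ is a concave function of the total demand of $I$.
\item Multicast, where requests belong to streams and $f(I)$ is a concave function of the number of streams present in $I$.
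\item Robust network design with single-path routing, where $f(I)=\max_{b\in\mathcal B}\sum_{i\in I}b_i$ for a set $\mathcal B$ of demand vectors. This includes virtual private networks.
\end{itemize}
A request may also consist of several pairs. We feed the pairs in one by one and evaluate $f$ on the set of requests they come from.

\paragraph{Polynomial time.}
Theorem~\ref{thm:main} places no restriction on computation, and its algorithm uses the optimal values of offline instances. Crude estimates of these values are almost as good.

\begin{theorem}\label{thm:poly}
There is a randomized $O(\log k\log\log k)$-competitive algorithm for online subadditive network design that runs in polynomial time, given value queries to $f$.
\end{theorem}

\paragraph{Algorithms that ignore the cost function.}
Offline, one random routing is within $O(\log k)$ of optimal in expectation for every $f$~\cite{FRT}. Online, this is impossible, so the queries to $f$ in Theorem~\ref{thm:main} are necessary.

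\begin{theorem}\label{thm:lb}
Every randomized online algorithm that does not query $f$ has competitive ratio $\Omega(\log^2k/\log\log k)$. This holds even if all requests share a sink and $f$ takes only the values $0$ and $1$.
\end{theorem}

We do not know whether the ratio $O(\log k)$ can be achieved for every $f$ deterministically, or in polynomial time. The bounds of \cite{BFU,CH} also apply to requests given by proper cut functions, which we do not treat.

\paragraph{Our Techniques.}
At each scale $r$ we group terminals into random clusters that cut a segment of length $\ell$ with probability $O(\ell/r)$. Each endpoint of a request walks through its cluster centers at increasing scales until it meets the other endpoint. If clusters have radius $\rho r$, this scale costs $O(\rho)$ times the optimum. In general one needs $\rho=\Theta(\log k)$, but $\rho$ can be smaller wherever the volume of balls grows slowly. Offline, the resulting values of $\rho$ telescope to $O(\log k)$.

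Online, the volumes change, and a point can see fast growth at every scale in turn. We therefore take the volume of a ball to be the least cost that a solution for the current requests must pay inside it. This volume certifies what we spend in the ball. When a request arrives, the volumes around it may already be close to those of the final solution, in which case its radii telescope. Otherwise it can be charged to a much cheaper solution, and these charges decay geometrically.

The two endpoints of a request can see very different growth, and yet they must reach a common cluster. To arrange this, we measure growth through a transform of the volume function that is Lipschitz in the location. Nearby endpoints then have comparable parameters and can share a clustering.

\subsection{Related Work}

Awerbuch and Azar~\cite{AA} introduced tree embeddings to buy-at-bulk network design. Gupta, Hajiaghayi and R\"acke~\cite{GHR} studied routings that are oblivious to the demands and costs in a known metric. Indyk et al.~\cite{IMSZ} observed that Bartal's embedding~\cite{Bartal} can be built online. Bartal, Fandina and Umboh~\cite{BFU} showed that the distortion of such embeddings must depend on the aspect ratio.

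Several of our ingredients come from earlier work. Ball carving with truncated exponential radii is due to Bartal~\cite{Bartal}. Adapting a partition to local volume growth, and telescoping over scales, are the ideas behind \cite{FRT} and \cite{ABN}. Closest to our choice of radii is the work of Kyng, Probst Gutenberg and Rieder~\cite{KPR}. They show offline that the random-shift clusterings of \cite{MPX} have a constant trade-off between radius and separation probability on average over scales. Classifying terminals by the demand around them appears in \cite{Umboh,GRTU}. Our lower bound combines a recursive high-girth construction, as in \cite{BFU}, with the random-walk argument of \cite{BCK}.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} sets up notation and reduces the problem to $O(\log k)$ scales. Section~\ref{sec:profile} defines growth profiles, and Section~\ref{sec:carve} analyzes a single random clustering. Theorems~\ref{thm:main}, \ref{thm:poly} and \ref{thm:lb} are proved in Sections~\ref{sec:main}, \ref{sec:poly} and \ref{sec:lb}.

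\section{Basics of Networks}\label{sec:prelim}

Let $X_i$ be the set of terminals of the first $i$ requests, let $X$ be the set of all terminals, and let $\ell_i=d(s_i,t_i)$. A request with $\ell_i=0$ or $f(\{i\})=0$ can be routed directly at no cost, so we assume there are none. We may route on walks, since deleting cycles does not increase \eqref{eq:cost}.

\begin{definition}[Networks]
A \emph{network} for the first $i$ requests is a finite metric space containing $(X_i,d)$, together with a path in its complete graph for each of these requests. Its cost is given by \eqref{eq:cost}. We write $\OPT_i$ for the infimum of the costs of such networks.
\end{definition}

The value $\OPT_i$ is determined by the input seen so far, and every offline solution is a network. We will compare our algorithm with an arbitrary network.

We view a network as a continuous space $W$ by replacing each edge $e$ with a segment of length $d(e)$. The shortest-path metric of $W$ extends $d$ and is also denoted by $d$. Balls $B(y,D)$ are closed, and $\delta_K(y)=d(y,K)$. For a point $y$ in the interior of an edge $e$, let $w(y)$ be the value of $f$ on the set of requests using $e$. For a finite set $Y$ of such points, let $w(Y)=\sum_{y\in Y}w(y)$. Let $\mu$ be the measure on $W$ with density $w$ with respect to length. Thus $\mu(W)$ is the cost of the network.

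\begin{lemma}\label{lem:level}
Fix a network.
\begin{enumerate}
\item[(a)] If the path of every request in $I$ meets a finite, vertex-free set $Y$, then $f(I)\le w(Y)$.
\item[(b)] Let $K$ be a nonempty set of vertices. For almost every $\theta$, the set $\delta_K^{-1}(\theta)$ is finite and vertex-free. For every measurable $F\ge0$,
\[\int_0^\infty\sum_{y\in\delta_K^{-1}(\theta)}F(y)w(y)\,d\theta=\int_W F\,d\mu .\]
\item[(c)] Suppose there are at most $k$ terminals and every request in $I$ has length at least $L$. Then $f(I)\le k^2\mu(W)/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from monotonicity and subadditivity. Part (b) is a change of variables, as $\delta_K$ is piecewise linear with slopes $\pm1$ on every edge. For (c), let $I'\subseteq I$ be the requests with a given pair $(s,t)$. Their paths meet $\delta_{\{s\}}^{-1}(\theta)$ for every $\theta\in(0,L)$, so (a) and (b) give $Lf(I')\le\mu(W)$. Now sum over the at most $k^2$ pairs.
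\end{proof}

Suppose for now that an upper bound $k\ge2$ on $|X|$ is known. For an integer $b$, let \emph{block} $b$ consist of the requests with $\ell_i\in[k^b,k^{b+1})$. We show that the blocks can be served separately.

\begin{lemma}\label{lem:blocks}
Given a network of cost $C$ for all requests, there are networks for the individual blocks whose costs sum to $O(C)$.
\end{lemma}

\begin{proof}
Fix a nonempty block $b$ with request set $I$. Put $L=k^b$, $\eta=L/k^7$, $\Lambda=k^5L$ and $\delta=\delta_X$. By Lemma~\ref{lem:level}(b), there are $\theta_1\in[\eta,2\eta]$ and $\theta_2\in[\Lambda,2\Lambda]$ whose level sets $Y_1,Y_2$ are finite and vertex-free, with
\[w(Y_1)\le\mu(\{\eta\le\delta\le2\eta\})/\eta,\qquad w(Y_2)\le C/\Lambda .\]
Route directly the requests of $I$ whose paths meet $Y_2$. This uses at most $k^2$ edges of length at most $kL$, so it costs at most $k^3L\cdot C/\Lambda=C/k^2$.

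The other paths stay in $\{\delta<\theta_2\}$. Keep their portions in $\{\delta\ge\theta_1\}$, at a cost of at most $\mu(\{\eta\le\delta\le2\Lambda\})$. Join each $y\in Y_1$ to a nearest terminal by an edge, to be used only by requests that passed through $y$. These edges cost at most $2\eta\,w(Y_1)$.

Each maximal subpath in $\{\delta\le\theta_1\}$ is connected and is covered by balls of radius $\theta_1$ around terminals. We can therefore replace it using the new edges at its ends and edges of length at most $4\eta$ between terminals. By Lemma~\ref{lem:level}(c), the latter cost at most $k^2\cdot4\eta\cdot f(I)\le4C/k^3$ in total.

So block $b$ has a network of cost at most $3\mu(\{k^{b-7}\le\delta\le k^{b+6}\})+5C/k^2$. Each point lies in at most $14$ of these regions, and at most $k^2$ blocks are nonempty. Summing proves the lemma.
\end{proof}

Call an instance \emph{bounded} if the algorithm is given $k\ge\max\{2,|X|\}$ and a number $L$ with $\ell_i\in[L,kL)$ for all $i$.

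\begin{corollary}\label{cor:reduce}
Let $\gamma(k)\ge1$ be nondecreasing. Suppose an algorithm for bounded instances has expected cost $O(\gamma(k)\log k)$ times the cost of any network. Then there is an $O(\gamma(k^2)\log k)$-competitive algorithm for all instances.
\end{corollary}

\begin{proof}
Assign each request to the first phase $m\ge0$ such that $k_m=2^{2^m}$ is at least the number of terminals seen so far. Run a separate copy of the algorithm on each block of each phase, with bound $k_m$. By subadditivity, the total cost is at most the sum of the costs of the copies. By Lemma~\ref{lem:blocks}, phase $m$ costs $O(\gamma(k_m)\log k_m)\OPT$ in expectation. The values $\log k_m$ grow geometrically, and the last phase has $k_m\le k^2$.
\end{proof}

From now until the end of Section~\ref{sec:poly} we consider a bounded instance. We fix a parameter $\gamma\ge1$, which is $1$ for Theorem~\ref{thm:main}. The \emph{scale} of level $j\in\mathbb Z$ is $r_j=8^jL/k^4$.

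\section{Growth Profiles}\label{sec:profile}

We first define the volume of a ball. It is the cost that no solution can avoid inside the ball, plus a small amount for each terminal.

\begin{definition}[Volume]
For $x\in X_i$ and $D\ge0$, let
\[M_i(x,D)=\inf\mu(B(x,D))+\frac{\OPT_i}{k}\,|X_i\cap B(x,D)|,\]
where the infimum is over all networks for the first $i$ requests.
\end{definition}

\begin{lemma}\label{lem:volume}
The volumes have the following properties.
\begin{enumerate}
\item[(a)] $M_i(x,D)\le M_{i'}(x',D')$ if $i\le i'$ and $D+d(x,x')\le D'$.
\item[(b)] If the points of $Z\subseteq X_i$ are more than $2D$ apart and all within $D'$ of $x$, then $\sum_{z\in Z}M_i(z,D)\le M_i(x,D+D')$.
\item[(c)] $0<\OPT_i/k\le M_i(x,D)\le2\OPT_i$.
\item[(d)] Some network for the first $i$ requests has $\mu(B(x,D))\le M_i(x,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting requests from a network does not increase $\mu$, which gives (a). In every network the balls $B(z,D)$ are disjoint subsets of $B(x,D+D')$, which gives (b). Parts (c) and (d) hold because the ball contains between $1$ and $k$ terminals, and $\OPT_i\ge\ell_1f(\{1\})>0$.
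\end{proof}

\begin{definition}[Profile]
For $x\in X_i$ and $j\in\mathbb Z$, let
\[\varphi^i_j(x)=\max_{D\ge0}\Big(\ln M_i(x,D)-\frac{D}{r_j}\Big),\qquad
\psi^i_j(x)=\sum_{m\ge1}2^{-m}\varphi^i_{j+m}(x),\qquad
\rho^i_j(x)=\gamma+\psi^i_j(x)-\varphi^i_j(x).\]
We call $\rho^i_j(x)$ the \emph{growth} at $x$.
\end{definition}

The maximum is attained. Indeed, $M_i(x,\cdot)$ is bounded, and it is upper semicontinuous as an infimum of right-continuous nondecreasing functions. Writing $\Delta_j=\varphi_{j+1}-\varphi_j$, we have
\begin{equation}\label{eq:rho}
\rho_j=\gamma+\sum_{m\ge0}2^{-m}\Delta_{j+m}.
\end{equation}

\begin{lemma}\label{lem:profile}
Fix $i$ and omit it from the notation.
\begin{enumerate}
\item[(a)] $\varphi_j$ is $(1/r_j)$-Lipschitz in $x$, and $\rho_j$ is $(2/r_j)$-Lipschitz.
\item[(b)] $0\le\Delta_j\le\rho_j$ and $\Delta_j\le8\Delta_{j+1}$. Also $\rho_j/8\le\rho_{j+1}\le2\rho_j$ and $\gamma\le\rho_j\le\gamma+\ln(2k)$.
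\item[(c)] $M(x,D)\le e^{\varphi_j(x)+D/r_j}$ for all $D$, and $M(x,2\rho_j(x)r_j)\ge e^{\varphi_j(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:volume}(a). For (b), the function $\beta\mapsto\max_D(\ln M(x,D)-\beta D)$ is convex and nonincreasing. Comparing its slopes on $[1/r_{j+2},1/r_{j+1}]$ and $[1/r_{j+1},1/r_j]$ gives $0\le\Delta_j\le8\Delta_{j+1}$. By Lemma~\ref{lem:volume}(c), all values $\varphi_j(x)$ lie in an interval of length $\ln(2k)$. The remaining inequalities in (b) now follow from \eqref{eq:rho}.

The first claim of (c) is the definition of $\varphi_j$. For the second, let $D$ attain $\varphi_j(x)$, so that $M(x,D)\ge e^{\varphi_j(x)}$. Using the same $D$ at level $j+1$ shows that $\Delta_j(x)\ge\frac78D/r_j$. Hence $D\le2\rho_j(x)r_j$.
\end{proof}

An \emph{endpoint} is a terminal together with a request that it belongs to, and its \emph{partner} $\bar x$ is the other endpoint of that request. For an endpoint $x$ of request $i$, we write $\varphi_j(x)$, $\psi_j(x)$, $\Delta_j(x)$ and $\rho_j(x)$ for the values at time $i$. Partners are thus evaluated at the same time.

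\section{Warm up: A Single Carving}\label{sec:carve}

We next cluster endpoints that have similar profiles. Fix the constants $c=2^{15}$ and $A=2c+13$. Let $j$ be a level, let $r=r_j$, and let $q\ge1$ and $h$ be real numbers. A \emph{$(j,q,h)$-carving} receives, in order of arrival, a fixed sequence of endpoints $x$ satisfying
\begin{equation}\label{eq:fit}
\rho_j(x)\le q\qquad\text{and}\qquad|\varphi_j(x)-h|\le cq .
\end{equation}

\paragraph{Algorithm.}
If $x$ is farther than $4qr$ from all existing centers, it becomes a \emph{center}. It then draws a radius $R_x=(4q+\xi)r$, where $\xi\in[0,q]$ is chosen independently with density $Ae^{-A\xi}/(1-e^{-Aq})$. In either case, $x$ is assigned to the oldest center $z$ with $d(x,z)\le R_z$. Such a center exists, and later centers do not change the assignment. Note that the set of centers is not random.

\paragraph{Analysis.}
Fix $i$ and a network $W$ for the first $i$ requests, and keep only the centers created by time $i$. The \emph{cell} of a center $z$ is the set of $y\in W$ for which $z$ is the oldest center with $d(y,z)\le R_z$. It has diameter at most $10qr$. The points in no ball form one additional cell. We first show that few centers can reach any given point.

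\begin{lemma}\label{lem:count}
Every $y\in W$ is within distance $5qr$ of at most $e^{(2c+12)q}$ centers.
\end{lemma}

\begin{proof}
Let $Z$ be the set of these centers, and let $z$ be the last of them, created at time $i'$. By \eqref{eq:fit}, Lemma~\ref{lem:profile}(c) and monotonicity, every $z'\in Z$ has $M_{i'}(z',2qr)\ge e^{h-cq}$. The points of $Z$ are more than $4qr$ apart and within $10qr$ of $z$. Lemmas~\ref{lem:volume}(b) and \ref{lem:profile}(c) give
\[|Z|\,e^{h-cq}\le M_{i'}(z,12qr)\le e^{h+cq+12q}.\qedhere\]
\end{proof}

The \emph{boundary} $\Gamma$ is the set of points that are at distance exactly $R_z$ from some center $z$ and lie in no older ball. Almost surely it is finite and vertex-free. Every point outside $\Gamma$ has a neighborhood contained in its own cell. Hence each connected subset of $W\setminus\Gamma$ lies in a single cell.

\begin{lemma}\label{lem:boundary}
$\E[w(\Gamma\cap U)]\le2A\,\mu(U)/r$ for every measurable $U\subseteq W$.
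\end{lemma}

\begin{proof}
Let $\vartheta=e^{-Aq}/(1-e^{-Aq})$. The density $\pi(D)$ of $R_z$ equals $\frac Ar(\Pr[R_z\ge D]+\vartheta)$ for $D\in[4qr,5qr]$, and is zero elsewhere. By independence of the radii and Lemma~\ref{lem:level}(b),
\[\E[w(\Gamma\cap U)]\le\int_U\sum_z\pi(d(y,z))\Pr[\text{$y$ lies in no ball older than $z$}]\,d\mu(y).\]
By Lemma~\ref{lem:count}, the integrand is at most
\[\frac Ar\Big(\sum_z\Pr[\text{$y$ is in the cell of $z$}]+e^{(2c+12)q}\vartheta\Big)\le\frac Ar\,(1+2e^{-q})\le\frac{2A}r.\qedhere\]
\end{proof}

\section{Subadditive Network Design}\label{sec:main}

In this section we show that, on a bounded instance, Algorithm~\ref{alg:main} has expected cost $O(\gamma\log k)$ times the cost of any network.

\paragraph{Intuition.}
At level $j$, an endpoint $x$ should join a cluster of radius about $\rho_j(x)r_j$, formed by endpoints with about the same value of $\varphi_j$. We round these two numbers to obtain a class, and run one carving per class. Rounding may put partners in different classes. If they are close, we give both the same class, which is harmless because profiles are Lipschitz. If they are far apart, the analysis will be able to separate them by a cheap cut.

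\paragraph{Algorithm.}
We use the levels $0,\dots,J$, where $J=O(\log k)$ is the least integer with $r_{J-1}\ge k^3L$. A \emph{class} is a pair $(p,a)$, where $p\ge1$ is a power of two and $a$ is an integer. For each level $j$ and class $(p,a)$ we maintain an independent $(j,p,ap)$-carving, created when first needed.

Each endpoint $x$ has a \emph{tentative class} $(p,a)$ at level $j$, chosen by any deterministic rule such that
\begin{equation}\label{eq:tentative}
\rho_j(x)\le p\le4\rho_j(x)\qquad\text{and}\qquad|\varphi_j(x)-ap|\le p .
\end{equation}
Suppose the endpoints of request $i$ have tentative classes $(p,a)$ and $(p',a')$, with $p\le p'$. The request is \emph{short} at level $j$ if $\ell_i\le1000\,p\,r_j$, and then both endpoints receive the class $(p',a')$. Otherwise it is \emph{long}, and each endpoint receives its tentative class.

Let $z_j(x)$ be the center assigned to $x$ by the carving of its class. A request is \emph{closed} at level $j$ if its endpoints have the same class and the same center there. Otherwise it is \emph{open} at level $j$.

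\begin{algorithm}
\caption{Algorithm for a Bounded Instance}\label{alg:main}
\begin{algorithmic}[1]
\WHILE{request $(s_i,t_i)$ arrives}
\FOR{$j=0$ \TO $J$}
\STATE Compute the classes of $s_i$ and $t_i$ at level $j$
\STATE Pass each endpoint to the carving of its class to obtain $z_j(s_i)$ and $z_j(t_i)$
\ENDFOR
\IF{the request is closed at some level}
\STATE Let $j$ be the lowest such level
\STATE Route along $s_i,\,z_0(s_i),\dots,z_j(s_i)=z_j(t_i),\dots,z_0(t_i),\,t_i$
\ELSE
\STATE Route along the edge $(s_i,t_i)$
\ENDIF
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\paragraph{Analysis.}
The classes depend only on the input, so every carving receives a fixed sequence. We start by checking that this sequence satisfies \eqref{eq:fit}, and that a class nearly determines the class at the next level.

\begin{lemma}\label{lem:class}
Suppose $x$ has class $(p,a)$ at level $j$. Then $\rho_j(x)\le p\le c\rho_j(x)$ and $|\varphi_j(x)-ap|\le cp$. If $j<J$, the class $(p',a')$ of $x$ at level $j+1$ has $p'\le2cp$, and it is one of $O(1)$ classes determined by $(p,a)$.
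\end{lemma}

\begin{proof}
The first claim is clear if $(p,a)$ is the tentative class of $x$. Otherwise it is the tentative class of $\bar x$, and $d(x,\bar x)\le1000\,p_0r_j$, where $\rho_j(x)\le p_0\le\min\{p,4\rho_j(x)\}$. By Lemma~\ref{lem:profile}(a),
\[p\le4\rho_j(\bar x)\le4(\rho_j(x)+2000p_0)\le32004\,\rho_j(x),\qquad|\varphi_j(x)-ap|\le p+1000p_0\le1001p .\]

For the second claim, apply the first at both levels. Lemma~\ref{lem:profile}(b) gives $p/(8c)\le p'\le2cp$ and $|a'p'-ap|\le cp'+\Delta_j(x)+cp=O(p')$.
\end{proof}

Fix a network $W$ for the whole instance, with measure $\mu^*$ and cost $C$. For $0\le j<J$, the \emph{label} of an endpoint consists of its classes and centers at levels $j$ and $j+1$. For a set $S$ of endpoints and a label $\lambda$, let $I_\lambda(S)$ be the set of requests that are open at level $j$ and have an endpoint in $S$ with label $\lambda$. Let $p_\lambda$ be the first coordinate of the level-$j$ class in $\lambda$, and define
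\[H_j(S)=\sum_\lambda p_\lambda r_j\,f(I_\lambda(S)).\]
Note that $H_j(S\cup S')\le H_j(S)+H_j(S')$. We write $H_j$ for the value on the set of all endpoints. These quantities account for the cost of the algorithm.

\begin{lemma}\label{lem:share}
The cost of Algorithm~\ref{alg:main} is at most $O(\gamma+\log k)\,C+O(1)\sum_{j<J}H_j$.
\end{lemma}

\begin{proof}
By subadditivity, we may bound each kind of edge separately.

The edge $(z_j(x),z_{j+1}(x))$ is used only by requests that are open at level $j$, and it is determined by the label $\lambda$ of $x$. By Lemma~\ref{lem:class}, its length is at most $5p_\lambda r_j+10cp_\lambda r_{j+1}=O(p_\lambda r_j)$. These edges cost $O(H_j)$.

There are at most $k^2$ edges $(x,z_0(x))$. Each has length $O(\gamma+\log k)\,r_0$ by Lemmas~\ref{lem:class} and \ref{lem:profile}(b). Since $r_0=L/k^4$, Lemma~\ref{lem:level}(c) bounds their cost by $O(\gamma+\log k)\,C$.

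Finally, the set $I$ of directly routed requests is open at level $J-1$. It costs at most $k^2\cdot kL\cdot f(I)\le r_{J-1}f(I)\le H_{J-1}$.
\end{proof}

Next we show that the endpoints of one class can be charged to \emph{any} network serving them, and only to the part of that network that lies near them.

\begin{lemma}\label{lem:charge}
Let $S$ be a nonempty, nonrandom set of endpoints of the first $i$ requests, all of class $(p,a)$ at level $j<J$. Take any network for the first $i$ requests, with measure $\mu$, and let $U=\{y:\delta_S(y)\le r_j\}$. Then $\E[H_j(S)]\le O(p)\,\mu(U)$.
\end{lemma}

\begin{proof}
Let $r=r_j$. By Lemma~\ref{lem:class}, we may split $S$ into $O(1)$ parts and assume that its endpoints also share their class at level $j+1$. Let $\Gamma_1$ and $\Gamma_2$ be the boundaries, in the given network, of the carvings of these two classes.

We construct a third carving, used only in this proof, with the following property. If $x\in S$ and its request is open at level $j$, then $x$ and $\bar x$ lie in different cells of the first or the third carving. The first carving already separates them if the request is short, by the definition of open. It also does so if $d(x,\bar x)>10pr$, by the bound on the diameter of a cell.

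In the remaining case the request is long and $d(x,\bar x)\le10pr$. Then $(p,a)$ is the tentative class of $x$. Let $\bar p$ be the first coordinate of the tentative class of $\bar x$, and put $q=p/100$. Since $1000\min\{p,\bar p\}r<d(x,\bar x)\le10pr$, we have $\rho_j(\bar x)\le\bar p<q$. In particular $q\ge1$. Moreover, $|\varphi_j(\bar x)-ap|\le11p\le cq$. So all such partners $\bar x$ can be passed to a single $(j,q,ap)$-carving, which is our third carving. As $\rho_j(x)\ge p/4$, Lemma~\ref{lem:profile}(a) gives
\[d(x,\bar x)\ge\frac r2\,(\rho_j(x)-\rho_j(\bar x))\ge0.12\,pr>10qr .\]
Thus $x$ is not in the cell of $\bar x$, as required. Let $\Gamma_3$ be the boundary of this carving, or the empty set if the case never occurs.

Choose $\theta$ uniformly from $(0,r)$, and let
\[Y=\delta_S^{-1}(\theta)\cup\big((\Gamma_1\cup\Gamma_2\cup\Gamma_3)\cap U\big).\]
By Lemmas~\ref{lem:level}(b) and \ref{lem:boundary}, $\E[w(Y)]\le(1+6A)\mu(U)/r$. Remove $Y$ from the network, and consider a connected component $Q$ that contains a point of $S$. We have $\delta_S<\theta$ on $Q$, so $Q\subseteq U$. Hence $Q$ avoids all three boundaries and lies in one cell of each carving. In particular, all endpoints of $S$ in $Q$ have the same label.

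If $x\in S\cap Q$ and its request is open, then $\bar x\notin Q$. The path of this request therefore meets a point of $Y$ adjacent to $Q$. By Lemma~\ref{lem:level}(a), $f(I_\lambda(S))$ is at most the weight of the points of $Y$ adjacent to components with label $\lambda$. Each point of $Y$ is adjacent to at most two components. So $\sum_\lambda f(I_\lambda(S))\le2w(Y)$, and multiplying by $pr$ finishes the proof.
\end{proof}

To decide which network to charge, we compare the profile seen by an endpoint with the profile of $W$. Let $\hat\mu$ be $\mu^*$ plus an atom of mass $C/k$ at each terminal, so that $\hat\mu(W)\le2C$. For $y\in W$ define
\[\varphi^*_j(y)=\max_{D\ge0}\Big(\ln\hat\mu(B(y,D))-\frac D{r_j}\Big),\qquad
\psi^*_j=\sum_{m\ge1}2^{-m}\varphi^*_{j+m},\qquad
\rho^*_j=\gamma+\psi^*_j-\varphi^*_{j-1}.\]
As before, $\varphi^*_j$ is $(1/r_j)$-Lipschitz and nondecreasing in $j$. In particular $\rho^*_j\ge1$. Since $M_i(x,D)\le\hat\mu(B(x,D))$, every endpoint satisfies $\varphi_j(x)\le\varphi^*_j(x)$ for all $j$.

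Call an endpoint $x$ \emph{late} at level $j$ if
\[\varphi_j(x)\ge\varphi^*_{j-1}(x)-\rho_j(x)/2,\]
and \emph{early} otherwise. This distinction does not depend on the random radii. We charge the late endpoints to $W$ itself.

\begin{lemma}\label{lem:late}
Let $S_j$ be the set of endpoints that are late at level $j$. Then $\sum_{j<J}\E[H_j(S_j)]\le O(\gamma\log k)\,C$.
\end{lemma}

\begin{proof}
Let $x\in S_j$ have class $(p,a)$. Since $x$ is late,
\[\rho_j(x)=\gamma+\psi_j(x)-\varphi_j(x)\le\rho^*_j(x)+\rho_j(x)/2,\]
so $\rho_j(x)\le2\rho^*_j(x)$. By Lemma~\ref{lem:profile}(b), we also have $\varphi_j(x)=\varphi_{j-1}(x)+\Delta_{j-1}(x)\le\varphi^*_{j-1}(x)+8\rho_j(x)$. Together with lateness, this gives $|\varphi_j(x)-\varphi^*_{j-1}(x)|\le8p$.

Now let $y\in W$ be within $r_j$ of $x$. Moving from $x$ to $y$ changes $\varphi^*_{j-1}$ by at most $8$ and $\rho^*_j$ by at most $9$. With Lemma~\ref{lem:class}, we get
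\[p\le20c\,\rho^*_j(y)\qquad\text{and}\qquad|ap-\varphi^*_{j-1}(y)|\le(c+16)p .\]
For a fixed $y$, the second inequality leaves $O(1)$ values of $a$ for each $p$. So the sum of $p$ over all classes with a late endpoint within $r_j$ of $y$ is $O(\rho^*_j(y))$. Applying Lemma~\ref{lem:charge} to each class with the network $W$, we obtain
\[\E[H_j(S_j)]\le O(1)\int_{\{\delta_X\le r_j\}}\rho^*_j(y)\,d\mu^*(y).\]

It remains to sum over levels. Fix $y$, and let $j_0$ be the lowest level $j\ge0$ with $\delta_X(y)\le r_j$. Because of the atoms, $\varphi^*_j(y)\in[\ln(C/k)-8,\,\ln(2C)]$ for all $j\ge j_0-1$. Write $\Delta^*_j=\varphi^*_{j+1}-\varphi^*_j$, so that $\rho^*_j=\gamma+\Delta^*_{j-1}+\sum_{m\ge0}2^{-m}\Delta^*_{j+m}$. Telescoping gives
\[\sum_{j_0\le j<J}\rho^*_j(y)\le\gamma J+3(\ln(2k)+8)=O(\gamma\log k).\]
Integrating against $\mu^*$ proves the lemma.
\end{proof}

For the early endpoints we use the networks that define the volumes. Locally, these are exponentially cheaper than $W$.

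\begin{lemma}\label{lem:early}
Let $S$ be the set of endpoints that are early at level $j<J$. Then $\E[H_j(S)]\le O(C)$.
\end{lemma}

\begin{proof}
Let $r=r_j$. For a power of two $p$ and an integer $h$, let $S_{p,h}$ be the set of $x\in S$ whose class has first coordinate $p$ and for which $\lfloor\varphi_j(x)\rfloor=h$. By Lemma~\ref{lem:class}, the endpoints of $S_{p,h}$ have $O(1)$ different classes.

Fix $p$ and $h$. For $x\in S_{p,h}$, let $D_x$ attain the maximum in $\varphi^*_{j-1}(x)$, and let $G_x=\varphi^*_{j-1}(x)-h$. Since $x$ is early and $r_{j-1}=r/8$,
\begin{equation}\label{eq:early}
G_x\ge\frac{\rho_j(x)}2\ge\frac p{2c}\qquad\text{and}\qquad\hat\mu(B(x,D_x))=e^{h+G_x+8D_x/r}.
\end{equation}
Go through $S_{p,h}$ in order of nonincreasing $D_x$. If $d(x,z)\le D_x+D_z$ for some previously selected $z$, put $x$ in the group of one such $z$. Otherwise select $x$ and let it start its own group. The balls $B(z,D_z)$ of the selected endpoints are disjoint, and the group $T_z$ of $z$ lies within $2D_z$ of $z$.

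Consider a group $T_z$. Let $x$ be its last endpoint to arrive, and let $i$ be the request of $x$. In any network, the points within $r$ of $T_z$ lie in $B(x,4D_z+r)$. By Lemmas~\ref{lem:volume}(d) and \ref{lem:profile}(c), some network for the first $i$ requests gives this ball mass at most
\[M_i(x,4D_z+r)\le e^{h+2+4D_z/r}.\]
We apply Lemma~\ref{lem:charge} with this network to each of the $O(1)$ classes in $T_z$. By \eqref{eq:early},
\[\E[H_j(T_z)]\le O(p)\,e^{h+4D_z/r}=O(p)\,e^{-G_z-4D_z/r}\,\hat\mu(B(z,D_z)).\]

Every $y\in B(z,D_z)$ has $|\varphi^*_{j-1}(y)-h|\le G_z+8D_z/r$. Hence
\[G_z+\frac{4D_z}r=\frac{G_z}2+\frac12\Big(G_z+\frac{8D_z}r\Big)\ge\frac p{4c}+\frac{|\varphi^*_{j-1}(y)-h|}2 .\]
Summing over the disjoint selected balls, we get
\[\E[H_j(S_{p,h})]\le O\big(p\,e^{-p/(4c)}\big)\int_We^{-|\varphi^*_{j-1}(y)-h|/2}\,d\hat\mu(y).\]
The sum of the integrand over all integers $h$ is $O(1)$, and so is the sum of $pe^{-p/(4c)}$ over all powers of two. Therefore $\E[H_j(S)]\le O(\hat\mu(W))=O(C)$.
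\end{proof}

We can now bound the competitive ratio. Since $J=O(\log k)$, Lemmas~\ref{lem:late} and \ref{lem:early} give $\sum_{j<J}\E[H_j]\le O(\gamma\log k)\,C$. By Lemma~\ref{lem:share}, the expected cost of Algorithm~\ref{alg:main} is $O(\gamma\log k)\,C$. Taking $\gamma=1$ and applying Corollary~\ref{cor:reduce} proves Theorem~\ref{thm:main}.

\section{Polynomial Time}\label{sec:poly}

The only step of Algorithm~\ref{alg:main} that is hard to compute is finding classes that satisfy \eqref{eq:tentative}. We show that this takes polynomial time when $\gamma=\Theta(1+\log\log k)$. We count a query to $f$, an operation on real numbers and the drawing of a radius as one step each.

We use two known facts, both of which hold for pseudometrics.
\begin{enumerate}
\item For a finite metric $(V',d')$ and a set $X'\subseteq V'$ of at most $k$ points, there is a random map $\pi:V'\to X'$ that fixes $X'$ and satisfies $\E[d'(\pi(u),\pi(v))]\le O(\log k)\,d'(u,v)$ for all $u,v$~\cite{CKR}.
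\item For a metric on at most $k$ points, one can compute in deterministic polynomial time a distribution over polynomially many trees on these points. No tree shrinks a distance, and every distance has expected stretch $O(\log k)$~\cite{CCGGP,FRT,Gupta}.
\end{enumerate}

\begin{lemma}\label{lem:estimate}
The volume $M_i(x,D)$ can be estimated to within a factor of $O(\log^2k)$ in deterministic polynomial time.
\end{lemma}

\begin{proof}
Let $b(u)=\max\{0,D-d(x,u)\}$. In any network, the part of an edge $(u,v)$ that lies in $B(x,D)$ has length
\[d'(u,v)=\min\{d(u,v),\,b(u)+b(v)\}.\]
Since $b$ is nonnegative and $1$-Lipschitz, $d'$ is a pseudometric. Thus $\mu(B(x,D))$ is the cost \eqref{eq:cost} of the network under $d'$.

Suppose each edge of a solution is replaced by a walk between the images of its ends. By subadditivity, the cost of the new solution is at most the sum, over the old edges, of the weight of the edge times the length of its walk. By the first fact, restricting to networks whose only vertices are $X_i$ therefore raises the infimum by a factor of $O(\log k)$. By the second, routing on the best of the trees for $(X_i,d')$ loses another factor of $O(\log k)$. Each of these routings is itself a network, and we can evaluate its cost with queries to $f$.

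The same procedure applied to $d$ estimates $\OPT_i$. This gives both terms of $M_i(x,D)$.
\end{proof}

By Lemma~\ref{lem:volume}(c), the maximum defining $\varphi_j(x)$ is attained at some $D\le r_j\ln(2k)$. Restricting $D$ to the first $O(\log k)$ multiples of $r_j$ changes it by at most $1$. In the series for $\psi_j(x)$, we may replace $\varphi_{j+m}$ by $\varphi_j$ for all $m>\log_2\ln(2k)$, which changes the sum by at most $2$.

Hence, for a suitable $\gamma=O(1+\log\log k)$, we can compute estimates $\tilde\varphi$ of $\varphi_j(x)$ and $\tilde\psi$ of $\psi_j(x)$ with additive error at most $\gamma/4$. The number $\frac32\gamma+\tilde\psi-\tilde\varphi$ lies in $[\rho_j(x),2\rho_j(x)]$. Round it up to a power of two $p$, and let $a$ be the integer nearest to $\tilde\varphi/p$. Then \eqref{eq:tentative} holds. The analysis of Section~\ref{sec:main} and Corollary~\ref{cor:reduce} now prove Theorem~\ref{thm:poly}.

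\section{Algorithms That Ignore the Cost Function}\label{sec:lb}

In this section we prove Theorem~\ref{thm:lb}.

\paragraph{Intuition.}
We hide a path in a graph of high girth and request every vertex, but let $f$ count only the requests on the path. An algorithm that cannot see $f$ routes most of these requests on disjoint edges. We then reveal the path and repeat the construction on each of its edges. The optimum pays for a single path throughout.

\paragraph{Construction.}
Let $g$ be a large multiple of $8$. There is a $4$-regular graph $G$ with girth greater than $g$ and $2^{O(g)}$ vertices~\cite{ES}. Orient it so that all in-degrees and out-degrees are $2$.

A \emph{gadget} on an edge $(u,u')$ of length $\ell$ has layers $1,\dots,g-1$, each a copy of the vertex set of $G$. For each arc from $v$ to $v'$, the copy of $v$ in each layer is joined to the copy of $v'$ in the next layer. We also join $u$ to all of the first layer and $u'$ to all of the last. All new edges have length $\ell/g$, so adding the gadget preserves existing distances. Projection to $G$ maps non-backtracking walks within the layers to non-backtracking walks. Hence the layers contain no cycle of length at most $g$.

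Start with a path $\Pi_0$ consisting of one edge $(o,o')$ of length $1$, and request $(o',o)$. There are $T=\lfloor g/\log_2g\rfloor$ rounds. In round $m$, add a gadget on every edge of $\Pi_{m-1}$ and request $(v,o)$ for every new vertex $v$. Then choose a uniformly random $g$-edge path across each new gadget, and let $\Pi_m$ be the concatenation of these paths. Finally, let $f(I)=1$ if $I$ contains the request of a vertex of $\Pi_T$, and let $f(I)=0$ otherwise.

\paragraph{Analysis.}
The function $f$ is monotone and subadditive. Each $\Pi_m$ has length $1$, and its vertices lie on $\Pi_T$. So $\OPT\le1$. The number of terminals is $k\le g^{T+1}2^{O(g)}=2^{O(g)}$.

\begin{lemma}
An algorithm that does not query $f$ has expected cost at least $Tg/32$.
\end{lemma}

\begin{proof}
For each pair of terminals, fix a shortest path between them in the graph of the first round that contains both. Replace each edge used by the algorithm with the corresponding path. The cost of the algorithm is at least the total length of the graph edges that the requests of vertices of $\Pi_T$ now use.

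Consider a gadget added in round $m$ on an edge of length $\ell$, and a vertex $v$ in one of its layers $g/4,\dots,3g/4$. The route of $v$ contains a simple path from $v$ to $o$ in the graph of round $m$. Let $Q_v$ consist of its first $g/8$ edges, which lie within the layers of the gadget. Since the algorithm does not query $f$, the paths $Q_v$ are independent of the choice of $\Pi_m$, given the earlier rounds.

Call such a vertex $v$ \emph{good} if it lies on $\Pi_m$ and the first edge of $Q_v$ does not. Given that $v$ lies on $\Pi_m$, each of its four edges lies on $\Pi_m$ with probability $1/2$. So the gadget has at least $g/4$ good vertices in expectation.

Let $v\ne v'$ be good. Traverse $Q_v$ backwards, follow $\Pi_m$ to $v'$, and then traverse $Q_{v'}$. This is a non-backtracking walk with at most $3g/4$ edges within the layers, so it is a simple path. Thus $Q_v$ and $Q_{v'}$ are edge-disjoint. The gadget therefore contributes at least $\frac g4\cdot\frac g8\cdot\frac\ell g=g\ell/32$ in expectation. Different gadgets have disjoint edge sets, and the lengths $\ell$ sum to $1$ in each round. The lemma follows.
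\end{proof}

Some outcome of the construction therefore forces an expected ratio of $\Omega(g^2/\log g)$. Since $g=\Omega(\log k)$, this proves Theorem~\ref{thm:lb}.

\end{document}
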